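\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{main}{Main Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\eps}{\varepsilon}

\title{ENTIRE CURVES IN HYPERSURFACES\\ OF DEGREE BELOW $2n$\\ IN PROJECTIVE SPACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n$ large and $d\ge(\frac32+\eps)n$, we show that all entire curves in almost
every hypersurface of degree $d$ in $\PP^n(\C)$ lie in lines. The same holds for the
small deformations, in almost every direction, of any union of $d$ hyperplanes. The
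constant $\frac32$ is optimal. For $d\ge(1+\eps)n$, the area of every entire curve
concentrates on the rational curves of degree at most $1/\eps$.
\end{abstract}

\section{Introduction and the main result}

According to the Kobayashi conjecture, a generic hypersurface $X\subset\PP^n$ of
degree $d\ge 2n-1$ should be hyperbolic, that is, free of entire curves. In lower
degree $d\ge n+2$, the Green--Griffiths--Lang conjecture predicts that all entire
curves lie in a proper algebraic subset of $X$. On a Zariski open set of equations,
these statements are known in arbitrary dimension for degrees of order $n^4$, by
B\'erczi and Kirwan \cite{BK}.

Examples came earlier and in lower degree. Duval \cite{Du04} found a hyperbolic sextic
surface. Huynh \cite{Hu} deformed a union of $2n$ generic hyperplanes into hyperbolic
hypersurfaces for $3\le n\le6$, and then obtained quadratic degree for all $n$
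\cite{Hu2}. Very recently, Guo, Hou and Xie \cite{GHX} proved that almost every
hypersurface of degree $d\ge2n-2$ is hyperbolic when $n$ is large. They announce the
same for $n\ge13$ \cite[\S1.7]{GHX}, and they treat surfaces in \cite{GHX2}.

Below $2n-2$ every hypersurface contains a line, so the best one can hope for is that
it contains no other entire curve. For $n+2\le d\le 2n-3$, even the algebraic
degeneracy of entire curves in almost every $X$ is left open in \cite[\S1.8]{GHX}. On
the algebraic side, Riedl and Yang \cite{RY} showed that lines are the only rational
curves on a very general $X$ with $d\ge(3n+1)/2$; see also \cite{CR22}. We prove the
analogue for entire curves in asymptotically the same range, and a weaker statement in
asymptotically the whole range of general type.

Let $V_d$ be the space of forms of degree $d$ on $\C^{n+1}$, and let $\omega$ be the
Fubini--Study form.

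\begin{main}
For every $\eps\in(0,1]$ there is $n_0$ with the following property. Let $n\ge n_0$,
$d\ge(1+\eps)n$ and $F_0\in V_d$. For Lebesgue almost every $S\in V_d$, and for all
$t\in\C$ outside a finite subset of $\C^*$, the hypersurface $X=\{S+tF_0=0\}$ satisfies:
\begin{itemize}
\item[\rm(i)] If $d\ge(\frac32+\eps)n$, every entire curve in $X$ is contained in a line.
\item[\rm(ii)] The union $\RR$ of the rational curves of degree at most $1/\eps$ in $X$
is a proper algebraic subset containing all rational and elliptic curves of $X$. For
every neighbourhood $\Omega$ of $\RR$ and every entire curve $f$ in $X$,
\[
\int_{|z|<r,\ f(z)\notin\Omega}(r-|z|)^2f^*\omega
=o\Big(\int_{|z|<r}(r-|z|)^2f^*\omega\Big)\qquad(r\to\infty).
\]
\end{itemize}
\end{main}

The value $t=0$ gives these conclusions for almost every hypersurface. Taking for $F_0$
a product of linear forms gives a statement of the type of \cite{Hu}, since a generic
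hypersurface of degree $d\ge 2n-2$ contains no line.

\begin{cor}
Let $n\ge n_0$, and let $\{h_i=0\}$ be any $d\ge(\frac32+\eps)n$ hyperplanes in $\PP^n$.
For almost every $S\in V_d$ and all small $\delta\ne0$, every entire curve in
$\Sigma_\delta=\{\delta S+h_1\cdots h_d=0\}$ lies in a line. If $d\ge2n-2$, then
$\Sigma_\delta$ is hyperbolic.
\end{cor}

Neither $\frac32$ in (i) nor $1$ in (ii) can be lowered (Section~\ref{s:disc}). The
theorem does not cover small $n$, and it does not give a Zariski open set of equations.

Our starting point is the strategy of \cite{GHX}, a transcendental form of the method
of Clemens and Voisin \cite{Cl,Vo}. A volume estimate shows that large discs move with
$X$ in all but a few directions of $V_d$. These variations and the linear vector fields
produce a moving subspace of small height containing the evaluation at the point. One
passes to an algebraic carrier of a limit current, and bounds the height from below by
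a Wronskian. All these ideas are taken from \cite{GHX}.

To go below $2n-2$ we use three further tools. Lemma~\ref{l:loc}, a quantitative
variant of Duval's localization theorem \cite{Du08}, removes the area carried by $\RR$.
Lemma~\ref{l:lift} moves a \emph{prescribed} disc exactly, so that this area does not
come back. Lemma~\ref{l:web} shows that small height forces the point to lie on a
slowly moving curve of bounded degree, in the spirit of the auxiliary lines of
\cite{Vo,CR19}. We then run the argument a second time, on the flag formed by the point
and the span of this curve.

\section{Notations and preparation}

We write $\D_r=\{|z|<r\}$ and $\D=\D_1$, and normalize $dd^c$ by
$dd^c\log|z|=\delta_0$. Currents have bidimension $(1,1)$. A current \emph{charges} a
set if it has positive mass on it.

\subsection{Ahlfors currents}

Let $(M,\omega)$ be a projective manifold with a K\"ahler form. Let $g_k:\D\to M$ be
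holomorphic discs of area $O(A_k)$, where $A_k\to\infty$, and let $w\ge0$ be a Lipschitz
function with compact support in $\D$. We call \emph{Ahlfors current} any subsequential
limit
\[
T(\alpha)=\lim A_k^{-1}\int_\D w\,g_k^*\alpha .
\]
It is positive. It is closed, because $\int dw\wedge g_k^*\gamma=O(\sqrt{A_k})$ for every
$1$-form $\gamma$. A rational or elliptic curve is the image of a doubly periodic map
$\wp$, and the discs $\wp(kz)$ show that it defines an Ahlfors current. If $M$ contains
an entire curve, it has a nonzero Ahlfors current. Indeed, Brody's lemma gives an
entire curve of area $O(r^2)$. Either it is rational, or its area tends to infinity and
is multiplied by at most $5$ from $r/2$ to $r$ for arbitrarily large $r$.

For an entire curve $f$, put $\langle f,\alpha\rangle_r=\int_{\D_r}(1-|z|/r)^2f^*\alpha$.

\begin{lem}\label{l:whit}
Let $\alpha$ be a continuous real $(1,1)$-form with $T(\alpha)\ge0$ for all Ahlfors
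currents $T$. Every entire curve $f$ of infinite area satisfies
$\liminf\,\langle f,\alpha\rangle_r/\langle f,\omega\rangle_r\ge0$.
\end{lem}

\begin{proof}
By compactness, for every $\delta>0$ there is $H$ such that
$\int w\,g^*\alpha\ge-\delta\int_\D g^*\omega-H$ for all discs $g$ and all $1$-Lipschitz
$w\ge0$ supported in $\D_{1/2}$. A Whitney partition of unity gives
$(1-|z|)^2=C\sum r_i^2w_i$. Here $w_i$ is such a weight transported to a disc of radius
$r_i$, on which $1-|z|$ is comparable to $r_i$, and these discs have bounded overlap.
Since $\sum r_i^2<\infty$, summing the inequalities for $f(rz)$ gives
$\langle f,\alpha\rangle_r\ge-C'\delta\langle f,\omega\rangle_r-C'H$.
\end{proof}

We use two facts from \cite[Chapter 4]{MS}. First (Gromov compactness),the graphs of discs of bounded area subconverge, as cycles in $\D\times M$, to the graph
of a disc plus finitely many vertical rational curves. Second, there are $\hbar,C,c>0$
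such that a holomorphic annulus in $M$ of area less than $\hbar$ has at most a fraction
$Ce^{-c\tau}$ of its area at logarithmic distance $\ge\tau$ from its boundary.

\subsection{Heights}

Let $K$ be the function field of a smooth projective curve $C$. The height of a nonzero
vector $a\in K^s$ is $h(a)=-\sum_{P\in C}\min_i\operatorname{ord}_Pa_i\ge0$, extended to
$\bar K$ with the usual normalization. Polynomials are measured by their coefficients,
subspaces by their Pl\"ucker coordinates, and curves in $\PP^n$ by their Chow forms.
The height is additive on products of polynomials. The height of a subspace does not
increase under a linear map defined over $\C$, and it is at most the sum of the heights
of the vectors of a basis.

An integral curve $\Gamma\subset\PP^n_K$ spreads to a surface in $C\times\PP^n$, on which
$\OO(1)^2=h(\Gamma)$. Intersecting this surface with a hypersurface $X$ of degree $d$
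defined over $\C$ gives
\begin{equation}\label{e:bez}
h(x)\le d\,h(\Gamma)\qquad\text{if } x\in\Gamma\cap X\text{ and }\Gamma\not\subset X.
\end{equation}

\subsection{Currents and algebraic curves}

The restriction of a closed positive current to an algebraic subset is closed, and it is
tangent to the smooth part of that subset \cite[Chapter III]{De}. By induction on the
dimension, such a current is a countable sum $T=\sum T_Z$ of closed positive currents,
where $T_Z$ is carried by an irreducible variety $Z$ and charges no proper subvariety
of $Z$. We call the $T_Z$ the \emph{pieces} of $T$.

\begin{lem}\label{l:bdpp}
Let $T_Z$ be a piece, $D$ a real divisor class on $M$, and $\phi:Z\dashrightarrow\PP^s$ a
rational map, possibly constant. If $D\cdot C\ge h(\phi|_C)$ for all curves $C\subset Z$
meeting some dense Zariski open set, then $T_Z\cdot D\ge\int T_Z\wedge\phi^*\omega$.
\end{lem}

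\begin{proof}
A class on a projective manifold which is nonnegative on all covering families of curves
is pseudo-effective \cite{BDPP}. So $D-\phi^*\OO(1)$ is pseudo-effective on a resolution
of $Z$ and $\phi$. Let $D'$ be rational with $D'-D$ ample, and let $\gamma$ be a curvature
form for $D'$. Then $D'-\phi^*\OO(1)$ is big. After multiplying by a section of the
conductor, we get for some $l$ a nonzero tuple $\sigma$ of sections of $lD'$ on $Z$ with
$dd^c\log\|\sigma\|=l(\phi^*\omega-\gamma)$ where $\sigma\neq 0$. Now
\[
\tfrac12dd^c\log(\|\sigma\|^2+\delta)\ge
\frac{\|\sigma\|^2}{\|\sigma\|^2+\delta}\,l(\phi^*\omega-\gamma),
\]
and $T_Z$ vanishes on the left side. Let $\delta\to0$, then $D'\to D$.
\end{proof}

The same regularization shows that, for a rational map $\phi$ on $M$ and any closed
positive $T$, the measure $T\wedge\phi^*\omega$ has finite mass where $\phi$ is regular.

\subsection{Generic equations}

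From now on $\eps$ is fixed, $n$ is large, and $d\ge(1+\eps)n$. We put
\[
j=\lfloor\eps d/10\rfloor,\qquad m=d-j .
\]
Let $\Fl_s$ be the variety of pairs $(x,\Lambda)$, where $\Lambda\subset\PP^n$ is an
$s$-plane and $x\in\Lambda$. Thus $\Fl_0=\PP^n$. We have $\dim\Fl_s\le(s+1)n$. The first
Chern form of $\Fl_s$, for a unitarily invariant metric, is
$(s+1)\omega_x+n\omega_\Lambda$, where $\omega_x,\omega_\Lambda$ are the two
Fubini--Study forms. If $X=\{F=0\}$ and $x\in X$, then $dF$ maps $T_{(x,\Lambda)}\Fl_s$ to
$\OO(d)_x$. Given a map $f$ from a Riemann surface to $\Fl_s$ whose first component $x$
takes values in $X$, a \emph{lift} of $G\in V_d$ is a holomorphic section $\xi$ of
$f^*T\Fl_s$ with $dF(\xi)=G(x)$.

\begin{lem}\label{l:gen}
For $F$ in a nonempty Zariski open subset of $V_d$, the hypersurface $X$ is smooth and:
\begin{itemize}
\item[\rm(a)] Every integral curve of degree at most $\sqrt d$ in $X$ is rational, of
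degree at most $1/\eps$.
\item[\rm(b)] If $Y\subset X$ is irreducible of dimension $\ge2$, or is an integral curve
of degree $>d^n$, then $\dim V_j/I_j(Y)\ge\eps^3d^{5/2}/1000$.
\item[\rm(c)] For every map $(x,\Lambda):C\to\Fl_s$ with $C$ of genus at most $1$,
$x(C)\subset X$ and $h(\Lambda)\le h(x)\le d^n$, the forms admitting a lift have
codimension at most $1$ in $V_d$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Integral curves of degree $\delta$ and geometric genus $g\le\delta^2/2$ depend on at
most $4g+(n+1)(\delta+1)$ parameters, and on at most $4g+(n+1)\delta$ if $g\ge1$. By
projection to a plane, such a curve imposes at least $d\delta-\delta^2/2$ conditions on
$V_d$ when $\delta\le\sqrt d$. This exceeds the number of parameters if $g\ge1$ or
$\delta>1/\eps$.

(b) Cut an integral surface in $X$ by a general hypersurface of degree
$\lfloor1/\eps\rfloor+1$. By (a), the surface has degree larger than
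$\delta=\lfloor\eps\sqrt d/2\rfloor$. Projecting it to $\PP^3$, we see that it imposes at
least $\binom{j+3}3-\binom{j-\delta+3}3\ge\delta(j-\delta)^2/2$ conditions on $V_j$. This
settles the case $\dim Y\ge2$. The components of the zero set of $F$ and $I_j(Y)$ have
total degree at most $d^n$. So a curve $Y$ of larger degree lies in a component
$Y'\subset X$ of dimension $\ge2$, and $I_j(Y)=I_j(Y')$.

(c) The triples formed by $F$, $C$ and such a map lie in finitely many algebraic
families. Stratify these into smooth varieties and apply generic smoothness to their
projections to $V_d$. Every first-order deformation of a generic $F$ is then followed by
$C$ and the map. Keeping $C$ fixed costs at most one condition.
\end{proof}

\section{Starting lemmas}

\subsection{Localization}

The first lemma extracts a disc of large but bounded area. The count of the points that
are not thin is similar to a lemma of Benjamini and Schramm \cite{BS}.

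\begin{lem}\label{l:win}
There is an absolute constant $C_1$ with the following property. Given $M$, $C_0$ and
$H$, there is $H'$ such that the following holds. Let $g:\D\to M$ be holomorphic, and let
$\theta,\lambda$ be finite absolutely continuous measures on $\D$, with $\theta$ carried
by $\D_{1/2}$ and
\[
\theta\le C_0\,g^*\omega,\qquad g^*\omega\le C_0\lambda,\qquad
\lambda(\D)\le\theta(\D),\qquad \theta(\D)\ge H'.
\]
Then there is a holomorphic $\psi:\D\to\D$ such that $\mu=\psi^*\theta(\D_{1/2})$
satisfies $\mu\ge H$ and $\psi^*\lambda(\D)\le\min(C_1\mu,H')$.
\end{lem}

\begin{proof}
We shall choose $R$, $H_1$, $H'$ large, in this order. Let $P\subset\bar\D$ consist of
$0$, $1$, and one point in each minimal dyadic square of $\lambda$-mass at least $H_1$.
Then $|P|\le2+\lambda(\D)/H_1$. Put $\delta(z)=\operatorname{dist}(z,P)$. Each disc
$B(z,\delta(z)/2)$ has $\lambda$-mass $O(H_1)$.

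Put $\rho_i=R^{-i}$, and choose nested maximal $\rho_i$-separated subsets
$P_i\subset P_{i+1}$ of $P$, $i\in\mathbb Z$. For $z\in\D_{1/2}\setminus P$, define $i$ by
$\rho_{i+1}<\delta(z)\le\rho_i$, and pick $p\in P_{i+4}$ within $\rho_{i+4}$ of a point of
$P$ nearest to $z$. Call $z$ \emph{thin} if no $p'\in P$ satisfies
$\rho_{i+5}\le|p-p'|\le\rho_{i-4}$.

A thin point lies in the first of the two annuli
\[
\Omega=\{\rho_{i+1}<|\zeta-p|<2\rho_i\}\ \subset\
\Omega^+=\{\rho_{i+3}<|\zeta-p|<\rho_{i-2}\}.
\]
Since $0,1\in P$, we have $i\ge4$, so $\Omega^+\subset\D$. On $\Omega^+$ we have
$|\zeta-p|/2\le\delta(\zeta)\le|\zeta-p|$. For a given $i$, distinct annuli $\Omega^+$ are
disjoint. Hence all the $\Omega^+$ have absolutely bounded overlap, and
$\lambda(\Omega^+)=O(H_1\log R)$.

Among the points that are not thin, take a maximal family for which the discs
$B(z,\delta(z)/10)$ are disjoint. The discs $\Omega=B(z,\delta(z)/4)$ cover all these
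points, and their doubles $\Omega^+\subset\D$ have absolutely bounded overlap. There are
$O_R(|P|)$ of them. Indeed, if $z$ is not thin, approximate $p'$ by $p''\in P_{i+6}$. Then
$0<|p-p''|<\rho_{i-5}$, so one of $p,p''$ belongs to $P_{i+6}\setminus P_{i-5}$. This
point determines $i$ up to $11$ choices, and it lies within $3\rho_{i-4}$ of $z$.

For a suitable absolute constant $C$, the sets $\Omega$ with
$\lambda(\Omega^+)>C\theta(\Omega)$ carry at most a quarter of $\theta$. The discs
$\Omega$ with $\theta(\Omega)<H$ carry $O_R(|P|H)$, which is at most half of $\theta$ for
$H_1,H'$ large. So some other $\Omega$ has positive $\theta$-mass. If it is a disc, let
$\psi$ be an affine map onto $\Omega^+$. If it is an annulus, then
\[
\int_{\Omega^+}g^*\omega\le CC_0\,\theta(\Omega)\le CC_0^2\int_\Omega g^*\omega .
\]
For $R$ large, the estimate for annuli forces $\int_{\Omega^+}g^*\omega\ge\hbar$, so
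$\theta(\Omega)\ge\hbar/(CC_0)$. Take $\psi(\zeta)=p+R^{-i-1/2+5\zeta/2}$. It maps $\D$
into $\Omega^+$ with multiplicity $O(\log R)$, and $\D_{1/2}$ covers $\Omega$ at least
$\frac1{10}\log R$ times. This suffices for $R$ large.
\end{proof}

\begin{lem}\label{l:loc}
There is an absolute constant $C_*$ with the following property. Let $T$ be an Ahlfors
current on $M$, let $U\subset M$ be a locally closed algebraic set, and let
$\phi:M\dashrightarrow M'$ be a rational map to a projective manifold, regular along $U$.
Let $\beta$ be a K\"ahler form on $M'$ and $0\le\alpha\le\beta$ a smooth form, with
\[
0<\int_UT\wedge\phi^*\beta\le2\int_UT\wedge\phi^*\alpha .
\]
Then there are discs $f_k:\bar\D\to\overline{\phi(U)}$, holomorphic up to the boundary,
with
\begin{equation}\label{e:dbl}
\int_\D f_k^*\beta\le C_*\int_{\D_{1/2}}f_k^*\alpha\longrightarrow\infty,
\end{equation}
all of whose Ahlfors currents are carried by $\phi(U)$.
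\end{lem}

\begin{proof}
Here $C$ denotes absolute constants. Let $M^\circ$ be the complement in $M$ of
$\bar U\setminus U$ and of the indeterminacy locus. Let $g_k,A_k,w$ define $T$. After
extraction, the measures $A_k^{-1}g_k^*\phi^*\alpha$ and $A_k^{-1}g_k^*\phi^*\beta$,
placed on the graphs, converge on $\D\times M^\circ$ to measures $\nu_\alpha\le\nu_\beta$.
These are finite over compact subsets of $\D$.

Cover the support of $w$ by the concentric halves of very small discs of equal radius
and bounded overlap. By the hypothesis, one of these discs, which we rescale to $\D$,
satisfies $\nu_\beta(\bar\D\times U)<Ca$, where $a=\nu_\alpha(\D_{1/2}\times L)>0$ for
some compact set $L\subset U$. Choose a continuous $\chi\ge0$ on $M^\circ$, which on $U$
is proper and $\ge1$, with $\int_{\bar\D\times M^\circ}\chi\,d\nu_\beta<Ca$.

Let $L_k$ be neighbourhoods decreasing to $L$, and let $\chi_k$ be compactly supported
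functions increasing to $\chi$. Let $\theta_k$ be the restriction of $g_k^*\phi^*\alpha$
to $\D_{1/2}\cap g_k^{-1}(L_k)$, and put
\[
\lambda_k=C^{-1}g_k^*(\chi_k\phi^*\beta+\kappa\omega),
\]
with $\kappa>0$ small. If $L_k$ and $\chi_k$ vary slowly enough, then
$\lambda_k(\D)\le aA_k/2\le\theta_k(\D)$. For a fixed $H$, Lemma~\ref{l:win} gives maps
$\psi_k$, with $\mu_k\to\mu\ge H$ after extraction. The discs $g_k\circ\psi_k$ have
bounded area. Their limit cycle has $\phi^*\alpha$-mass at least $\mu$ on
$\bar\D_{1/2}\times L$, and total $\chi\phi^*\beta$-mass at most $C\mu$. A component with
positive $\phi^*\alpha$-mass on $L$ lies in $\bar U$ and meets $U$.

If the rational components carry half of the mass on $L$, one of them satisfies
$0<\int\phi^*\beta\le C\int\phi^*\alpha$. A doubly periodic parametrization of its image
gives the $f_k$.

Otherwise, for every $H$, the limit disc $g$ lies in $\bar U$ and
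\[
\int_\D g^*(\chi\phi^*\beta)\le C\mu,\qquad\int_{\D_{1/2}}g^*\phi^*\alpha\ge\mu/2 .
\]
The map $\phi\circ g$ extends holomorphically to $\D$. Shrink $\D$ slightly and let
$H\to\infty$ to get \eqref{e:dbl}. The fraction of the area outside the compact set
$\phi(U\cap\{\chi\le R\})$ is $O(1/R)$, which proves the last assertion.
\end{proof}

By the Schwarz lemma, it follows that a curve charged by an Ahlfors current is rational
or elliptic, as in \cite{Du06}.

\subsection{Moving a disc with the hypersurface}

For $f:\bar\D\to\Fl_s$, let $A$ be its area for $\omega_x+\omega_\Lambda$. Let
$\mathsf g\ge0$ be the solution of $dd^c\mathsf g=-f^*(\omega_x+\omega_\Lambda)$ that
vanishes on $\partial\D$. Its mean on $|z|=r$ is at most $A\log(1/r)$. We fix a
Hermitian norm on $V_d$.

\begin{lem}\label{l:lift}
For $0<\eta<\frac1{10}$ and $s\ge0$ there is $c=c(\eta,s)$ with the following property.
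Let $F_0\in V_d$. For almost every $S$, for every $F=S+tF_0$ defining a smooth $X$, and
for every $f:\bar\D\to\Fl_s$ with $x(\bar\D)\subset X$ and $A$ large enough, there are a
subspace $B\subset V_d$ of codimension at most $c\,d^2\log d$ and a linear map
$G\mapsto\xi_G$ from $B$ to lifts on $\bar\D_{1-2\eta}$, with
\[
\|\xi_G\|\le\|G\|\,e^{\eta A+\mathsf g}.
\]
\end{lem}

\begin{proof}
Constants $c_i$ depend only on $\eta$ and $s$. Put $a=\lceil A\rceil$. Polynomials in $z$
carry the $L^2$ norm of the unit circle.

\emph{Step 1: a polynomial model.} A real analytic positive definite matrix on the circle
can be written $b^*b$, with $b$ holomorphic and invertible on $\bar\D$ \cite{WM}. So
$\Lambda$ has a holomorphic frame $b$ which is orthonormal on $\partial\D$, and
$x=[be]$ for a nowhere zero holomorphic vector $e$ of norm $1$ on $\partial\D$. Then
\[
\mathsf g=-\log\|be\|-\log\|\wedge^{s+1}b\|.
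\]
Write $y=(b,e)$ and $\hat G(y)=G(be)$, a form of degree $2d$. A variation $\dot y$ gives a
tangent vector to $\Fl_s$ of norm $O(\|\dot y\|e^{\mathsf g})$. So it suffices to solve
$d\hat F_y(\dot y)=\hat G(y)$ with $\|\dot y\|\le\|G\|e^{2\eta a/3}$.

Since $X$ is smooth, the partial derivatives of $\hat F$ have no common zero along $y$. At
some point of $|z|=\frac12$ we have $\|be\|\ge2^{-a}$. There one of these derivatives,
say $\varphi$, has modulus at least $e^{-da}$ for $a$ large. Also $\varphi$ is bounded
independently of $f$. Let $P_1$ be the monic polynomial formed by the zeros of $\varphi$
in $\bar\D_{1-\eta}$. By the inequalities of Jensen and Harnack, $\deg P_1\le c_1da$ and
$|\varphi|\ge|P_1|e^{-c_1da}$ on $\bar\D_{1-2\eta}$. Let $P$ be the polynomial of degree
$c_2da$ obtained by multiplying $P_1$ by a power of $z$. For a large integer $c_2$, the
maximum principle gives
\begin{equation}\label{e:div}
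\sup_{\bar\D_{1-2\eta}}|\rho/\varphi|\le\sup_{\D}|\rho|
\qquad\text{for every holomorphic $\rho$ divisible by $P$.}
\end{equation}
Truncate the Taylor series of $y$ at degree $D=c_3da$, and add the remainder of the tail
modulo $P^2$. By Hermite's formula on $|z|=1-\eta/2$, this remainder has norm at most
$1$ for $c_3$ large. We get a polynomial tuple $g$ of degree at most $D$, with
$g\equiv y\bmod P^2$ and $\|g\|\le s+3$. In particular $P^2$ divides $\hat F(g)$.

\emph{Step 2: an isotropic variety.} For fixed $a$, consider the algebraic set of all
$(S,t,g,P,Q,\lambda,\theta,\zeta)$ with the following properties. The polynomial $P$ is
monic of degree $c_2da$, the tuple $g$ has degree at most $D$, and $\hat F(g)=P^2Q$. The
linear form $\lambda$, on polynomials of degree at most $2dD$, vanishes on the multiples
of $P$. Finally, $\theta$ and $\zeta$ are the covectors
\[
\theta(G)=\lambda(\hat G(g)),\qquad\zeta(\dot g)=\lambda(d\hat F_g(\dot g)),
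\]
and $\theta(F_0)=0$. There are $O(d^2a)$ equations, of degree at most $2d+1$. Put
$E=e^{\eta a/2}$, and let $\mathcal L$ be the closure of the image of this set in the space
of the $(S,\theta,g,E\zeta)$. By B\'ezout's theorem, the components of $\mathcal L$ have
total degree at most $\exp(c_4ad^2\log d)$ for $a$ large. Applying $\lambda$ to the
differential of $\hat F(g)=P^2Q$ gives $\theta\cdot dS+\zeta\cdot dg=0$. Hence, on the
smooth part of $\mathcal L$,
\begin{equation}\label{e:iso}
d\theta\wedge dS=-E^{-1}\,d(E\zeta)\wedge dg .
\end{equation}

\emph{Step 3: a volume estimate.} Let $p=\lceil2c_4\eta^{-1}d^2\log d\rceil$ and
$N=\dim V_d$; we may assume $p\le N$. Call $S$ \emph{$a$-bad} if, for some $t,g,P,Q$ with
$\|g\|\le s+3$, there is a $p$-dimensional space of admissible $\lambda$ whose nonzero
elements satisfy $E\|\zeta\|<\|\theta\|$. The unit ball of the corresponding space of
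covectors $\theta$ then projects, on some set $I$ of $p$ orthonormal coordinates, onto a
set containing a ball of radius depending only on $N$. Let $\pi_I=(S,\theta_I)$. To bound
the volume of the $a$-bad $S$ in a fixed ball, it is enough to bound the volume of
$\pi_I(\mathcal L\cap\mathbb B(r_0))$, for each $I$ and a fixed $r_0$.

Let $\mathcal L_0$ be a component of dimension $l=O(a)$ that dominates $\C^{N+p}$. At a
smooth point where $d\pi_I$ is onto, let $\sigma$ be its right inverse of least norm, and
let $\sigma_0$ be the restriction of $\sigma$ to $\C^I\times\C^I$. The pullback of
$d\theta\wedge dS$ by $\sigma_0$ is the standard symplectic form. Taking determinants in
\eqref{e:iso} gives $\det\sigma_0^*\sigma_0\ge E^{2p}$. Since $\sigma^*\sigma\ge\mathrm{Id}$,
the coarea Jacobian $1/\det\sigma^*\sigma$ is at most $E^{-2p}$.

Take $r=(l+1)r_0$ and $l'=l-N-p$. The volume of $\mathcal L_0\cap\mathbb B(r)$ is at most
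$\deg\mathcal L_0\cdot\pi^lr^{2l}/l!$. By Lelong's inequality, a general fibre that meets
$\mathbb B(r_0)$ has volume at least $\pi^{l'}(r-r_0)^{2l'}/l'!$ in $\mathbb B(r)$. The
coarea formula therefore gives
\[
\operatorname{vol}\pi_I(\mathcal L\cap\mathbb B(r_0))
\le a^{O(N)}\exp(c_4ad^2\log d)\,E^{-2p}\le a^{O(N)}e^{-c_4a}.
\]
By the Borel--Cantelli lemma, almost every $S$ is $a$-bad for only finitely many $a$.

\emph{Step 4: the lifts.} Suppose that $S$ is not $a$-bad, and take $g,P$ from Step~1. The
map $\dot g\mapsto d\hat F_g(\dot g)\bmod P$ is onto $\C[z]/(P)$, because the partial
derivatives have no common zero at the roots of $P$. Let $\dot g_G$ be the solution of
least norm of $d\hat F_g(\dot g)\equiv\hat G(g)\bmod P$. The transpose of
$G\mapsto\dot g_G$ sends $\zeta$ to $\theta$. If it had $p+1$ singular values larger than
$E$, we could impose $\theta(F_0)=0$ and find that $S$ is $a$-bad. So
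$\|\dot g_G\|\le E\|G\|$ on a subspace $B$ of codimension at most $p$.

The function $\rho=\hat G(y)-d\hat F_y(\dot g_G)$ is divisible by $P$, and it is
$O(\sqrt DE\|G\|)$. Add $\rho/\varphi$ to the component of $\dot g_G$ that corresponds to
$\varphi$. By \eqref{e:div}, this gives an exact solution with the required bound.
\end{proof}

\subsection{Wronskians}

Let $u,v$ be variable linear forms on $\C^{n+1}$. For $x\in\PP^n(K)$, we regard $u(x)$ as
a polynomial in $u$, of height $h(x)$. We use Green's restriction theorem \cite{Gr} in
the following form. If a standard graded algebra $\A$ over an infinite field has
$\dim\A_i\le i$, then a general linear form maps $\A_l$ onto $\A_{l+1}$ for all $l\ge i-1$.

\begin{lem}\label{l:web}
For $0<c<1$ there are $k=k(c)$ and $C(c)\ge1$ such that the following holds for $d$
large. Let $h(x)>0$. Let $W\subset K[u]$ be a $K$-vector space of forms of one degree,
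of dimension at most $d/c$, containing a nonzero multiple of $u(x)^m$. Assume that
\begin{equation}\label{e:small}
h(W)\le(m-cd)\,h(x).
\end{equation}
Then there is a polynomial $\Psi(u,v)$, of degree at most $k$ in $v$, such that
\begin{equation}\label{e:psi}
h(\Psi)\le C(c)\,h(W)/d^2,
\end{equation}
and $\Psi$ is divisible by the Chow form of an integral curve $\Gamma\ni x$ over $\bar K$.

The polynomial $\Psi$ is constructed algebraically from $W$ alone. Whenever it is defined,
\eqref{e:psi} holds without \eqref{e:small}.
\end{lem}

\begin{proof}
\emph{Step 1: the algebra of symbols.} Consider differential operators in $u$ with
coefficients in $K(u)$. Let $J_i$ be the space of homogeneous operators of order $i$ that
agree on $W$ with an operator of lower order. Composing with a derivation shows that
$J=\bigoplus J_i$ is an ideal of the algebra of symbols $K(u)[\partial]$. The quotient $\A$
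has dimension $\dim W$. The Euler operator $\partial_u$ belongs to $J_1$.

Let $(w_b)$ be a basis of $W$, and let $(D_a)$ be a homogeneous basis of $\A$. The
Wronskian $\det(D_aw_b)$ is nonzero, and a change of the basis of $\A$ multiplies it by
the determinant of that change. If the $D_a$ have coefficients in $\C$, or in $\C[v]$, the
Wronskian is a polynomial of height at most $h(W)$, since it is linear in the Pl\"ucker
coordinates.

Let $\OO$ be the local ring of $K[u]$ at the prime $u(x)$. The image of $\OO[\partial]$ in
$\A$ is a free graded $\OO$-module. Let $\bar\A$ be its reduction, which has the same
Hilbert function as $\A$. Let $\mathfrak b\subset\bar\A$ be the ideal generated by the
$\partial_v$ with $v\in K^{n+1}$, $v(x)=0$. Put $\sigma=\lfloor cd\rfloor$. We claim that
\begin{equation}\label{e:b}
(\bar\A/\mathfrak b)_i\ne0\qquad(i\le\sigma).
\end{equation}
Otherwise $\bar\A$ has a basis of monomials in these $\partial_v$ and in one more
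derivation, the latter occurring fewer than $\sigma$ times. The Wronskian of this basis
is divisible by $u(x)^{m-\sigma+1}$. It is an $\OO$-basis, so the Wronskians with complex
coefficients are divisible by the same power. This contradicts \eqref{e:small}.

\emph{Step 2: the polynomial $\Psi$.} Put $k=\lceil5/c^2\rceil$. Some
$i\in[\sigma/4,\sigma/2]$ has $\dim\A_i\le k\le i$. By Green's theorem, from there on a
general $\partial_v$ maps each graded piece of $\A$, and of $\bar\A$, onto the next. As
$\A_\sigma\ne0$, the dimension is constant and positive on an interval
$[i_1,i_1+l]\subset[\sigma/2,\sigma]$ with $l\ge\sigma/(3k)$. We take the first such
interval with $l=\lceil\sigma/(3k)\rceil$.

On this interval the determinants of $\partial_v:\A_i\to\A_{i+1}$ are nonzero polynomials
in $v$. They are proportional, since the $\partial_v$ commute. Let $\Psi\in K[u,v]$ be
the proportional polynomial whose coefficients in $v$ are coprime. Choose bases of
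constant monomials for the $\A_i$, except for $i_1<i\le i_1+l$, where we use the basis of
$\A_{i_1}$ multiplied by $\partial_v^{\,i-i_1}$. By Gauss's lemma, the resulting
Wronskian is divisible by $\Psi^{l(l+1)/2}$. This gives \eqref{e:psi}. The construction
has used only that $\A_\sigma\ne0$.

For a general $v_0$, the endomorphisms $\partial_{v_0}^{-1}\partial_v$ of $\A_{i_1}$
commute. So, over the algebraic closure of $K(u)$, the polynomial $\Psi$ is a product of
linear forms $v(\gamma(u))$. Since $\partial_u=0$ in $\A$, we have $u(\gamma(u))=0$.

In $\OO$-bases, the determinant has nonzero reduction, so it equals $\Psi$ up to a unit
of $\OO$. By \eqref{e:b}, this reduction vanishes when $v(x)=0$. Hence $\Psi$ has an
irreducible factor $\Psi_0$ over $\bar K$ whose reduction modulo $u(x)$ is nonzero and
divisible by $v(x)$. Its branches $\gamma$ are distinct and conjugate.

\emph{Step 3: the branches have rank one.} Suppose that the multivalued map
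$u\mapsto[\gamma(u)]$ has rank at least $2$. For general $v_0,v_1\in\C^{n+1}$, put
\[
\psi=\Psi_0(u,v_0+\tau v_1),\qquad g=(\nabla_v\Psi_0)(u,v_0+\tau v_1),\qquad
\delta_a=\psi_\tau\partial_{u_a}-\psi_{u_a}\partial_\tau .
\]
At a root $\tau$ of $\psi$, the vector $g$ is a nonzero multiple of the corresponding
branch. So some component $\Theta$ of some $g\wedge\delta_ag\wedge\delta_bg$ is nonzero at
one root, and therefore at all of them. The resultant of $\psi$ and $\Theta$ in $\tau$ is
thus a nonzero polynomial in $u$. It is homogeneous of degree at most $10k$ in the
coefficients of $\Psi_0$.

At a general point of the hyperplane $u(x)=0$, consider the root given by the factor
$v(x)$. If this factor is multiple, then $g=0$ there. If it is simple, the branch is
regular and equals $x$ along the hyperplane, so it has rank at most $1$ there. In both
cases $\Theta=0$. Hence $u(x)$ divides the resultant, and $h(x)\le10k\,h(\Psi_0)$. For
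$d$ large this contradicts \eqref{e:small} and \eqref{e:psi}.

The map $\gamma$ is not constant, because $u(\gamma(u))=0$. So its image is dense in an
integral curve $\Gamma$. Its graph has dimension $n$ and lies in the irreducible
$n$-dimensional variety $\{(u,\gamma):\gamma\in\Gamma,\ u(\gamma)=0\}$, so it is dense
there. Thus $\Psi_0$ is the Chow form of $\Gamma$. It vanishes whenever $u(x)=v(x)=0$,
which means that $x\in\Gamma$.
\end{proof}

In this situation, let $\Lambda$ be the span of all the curves through $x$ whose Chow
forms divide $\Psi$. It is defined over $K$, and $\dim\Lambda\le k$. It is spanned by
points at which these curves meet complex hyperplanes. Such points have height at most
$h(\Psi)$, so
\begin{equation}\label{e:span}
h(\Lambda)\le(k+1)\,C(c)\,h(W)/d^2 .
\end{equation}

\section{Proof of the Main Theorem}

We fix the constants
\[
c_1=\eps/4,\qquad k_1=k(c_1),\qquad c_2=1/(k_1+1),\qquad k_2=k(c_2),\qquad
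\rho=2(k_1+1)C(c_1)/d .
\]
Then we choose $0<\eta<\frac1{10}$ with
\begin{equation}\label{e:eta}
15C_*\eta\le\eps/20,\qquad15C_*\eta\,(k_1+1)\le1/(4C(c_2)).
\end{equation}
Finally we take $n$ large. In particular $\rho<1$, and the codimension $O(d^2\log d)$ in
Lemma~\ref{l:lift}, for $s\le k_1$, is smaller than the bound in Lemma~\ref{l:gen}(b).

For almost every $S$, Lemma~\ref{l:lift} applies for all $s\le k_1$, and $S$ lies in the
open set of Lemma~\ref{l:gen}. Then $F=S+tF_0$ lies in this open set for all $t$ outside a
finite subset of $\C^*$. We fix such an $F$.

\subsection{From lifts to subspaces of small height}

Let $\mathcal E=V_d\oplus\mathfrak{gl}_{n+1}$. Given $B\subset V_d$, with orthogonal
projection $\Pi$, and $x\in X$, define $e_x\in\mathcal E^*$, up to a scalar, by
\[
e_x(G,M)=(\Pi G)(x)+dF_x(Mx).
\]
Suppose that $f=(x,\Lambda)$ has lifts $\xi_G$, linear in $G\in B$. Since $\Fl_s$ is
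homogeneous, the map
\begin{equation}\label{e:onto}
\mathcal E\longrightarrow f^*T\Fl_s,\qquad(G,M)\longmapsto\xi_{\Pi G}+M\cdot f
\end{equation}
is onto at every point. The image of its transpose is a moving subspace
$W\subset\mathcal E^*$, of dimension $r=\dim\Fl_s$, which contains $e_x$.

We next turn such a $W$ into a space of polynomials. Let $Y\subset X$ be irreducible with
$\dim V_j/I_j(Y)>\operatorname{codim}B$. Solving linear equations over $\C(u)$ in a
complement of $I_j(Y)$, we find a homogeneous polynomial map $u\mapsto R(u)\in V_j$, not
identically zero on $Y$, with $R(u)u^m\in B$ for all $u$. The linear map
\begin{equation}\label{e:poly}
\mathcal E^*\longrightarrow\C[u],\qquad\lambda\longmapsto\lambda\big(R(u)u^m,0\big)
\end{equation}
sends $e_x$ to a nonzero multiple of $u(x)^m$, for $x$ in a dense open subset of $Y$. It
increases neither dimensions nor heights. When we apply Lemma~\ref{l:web} to $W$, we mean
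its image under \eqref{e:poly}.

\begin{lem}\label{l:cur}
Let $s\le k_1$ and $0<\rho'\le1$. Let $f_k:\bar\D\to\Fl_s$ be discs over $X$ that satisfy
\eqref{e:dbl} with $\alpha=\omega_x$ and $\beta=\omega_x+\omega_\Lambda/\rho'$. Then
there are a subspace $B$, of codimension bounded as in Lemma~\ref{l:lift}, and an Ahlfors
current $T$ on $\Fl_s\times\mathrm{Gr}(r,\mathcal E^*)$, which lies over an Ahlfors
current of the $f_k$ and is carried by $\{x\in X,\ e_x\in W\}$, such that
$T(\omega_x)>0$, $T(\omega_\Lambda)\le3C_*\rho'\,T(\omega_x)$ and
\begin{equation}\label{e:cur}
T(\omega_W)\le(s+1+15C_*\eta r)\,T(\omega_x)+n\,T(\omega_\Lambda).
\end{equation}
\end{lem}

\begin{proof}
Lemma~\ref{l:lift} gives subspaces $B_k$, which we may assume converge to $B$, and maps
$W_k$ on $\bar\D_{1-2\eta}$. Let $\Phi_k$ be the logarithm of the norm of the $r$-th
exterior power of \eqref{e:onto}. Then
\[
dd^c\Phi_k=W_k^*\omega_W-f_k^*\big((s+1)\omega_x+n\omega_\Lambda\big),\qquad
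-O(1)\le\Phi_k\le O(1)+r(\eta A_k+\mathsf g_k).
\]
The lower bound comes from $\mathfrak{gl}_{n+1}$. For $1-3\eta\le R\le1-2\eta$, the mean of
$\Phi_k$ on $|z|=R$ is therefore at most $5\eta rA_k+O(1)$. Put
$w_R=\log^+\big(R/\max(|z|,\frac12)\big)$. Jensen's formula gives
\[
\int w_R\,dd^c\Phi_k\le5\eta rA_k+O(1).
\]
The choice $R=1-2\eta$ shows that $W_k$ has area $O(A_k)$ on $\D_{1-5\eta/2}$. The choice
$R=1-3\eta$ gives a weight that defines $T$. This weight is at most $1$, and at least
$\frac13$ on $\D_{1/2}$. So $T(\omega_x)\ge1/(3C_*)$ by \eqref{e:dbl}, and both
inequalities follow. The condition $e_x\in W$ passes to the limit because
$\Pi_k\to\Pi$.
\end{proof}

\subsection{Two applications of the Wronskian}

\begin{prop}\label{p:key}
Let $U\subset X$ be a constructible set charged by an Ahlfors current. Then there are a
nonconstant map $x:C\to X$ from a projective curve, with generic point in $U$, and an
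integral curve $\Gamma\subset X_{\bar K}$ through $x$, such that $\deg\Gamma\le k_2$ and
$h(\Gamma)<h(x)$.
\end{prop}

\begin{proof}
It is enough to find $x:C\to X$ with generic point in $U$, and a subspace $W\ni e_x$ of
dimension at most $(k_1+1)n$, such that \eqref{e:poly} is available and
\begin{equation}\label{e:goal}
h(W)<\frac d{2C(c_2)}\,h(x).
\end{equation}
Indeed, Lemma~\ref{l:web} with $c=c_2$ then gives $\Gamma\ni x$ with $h(\Gamma)<h(x)/d$,
and $\Gamma\subset X$ by \eqref{e:bez}. Since $n\le(1-\eps/2)d$, we also note that
\begin{equation}\label{e:gap}
n+1+\eps d/20<m-c_1d .
\end{equation}

\textbf{Case 1.} \emph{Some rational or elliptic curve $Y$ of degree at most $d^n$ has its
generic point in $U$.} Let $C$ be its normalization. We use the lifts of
Lemma~\ref{l:gen}(c), for which $\operatorname{codim}B\le1<\dim V_j/I_j(Y)$. With $s=0$ we
get $h(W)=(n+1)h(x)$. By \eqref{e:gap}, Lemma~\ref{l:web} applies with $c=c_1$. By
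\eqref{e:span}, it gives $\Lambda\ni x$ of dimension $s\le k_1$ with
$h(\Lambda)\le\rho\,h(x)$. The lifts along $(x,\Lambda)$ give a new $W$, of height
$(s+1)h(x)+n\,h(\Lambda)=O_\eps(1)\,h(x)$. This is \eqref{e:goal}.

\textbf{Case 2.} \emph{There is no such curve.} Suppose that an irreducible $Y$ has its
generic point in $U$ and is charged by an Ahlfors current. If $Y$ is a curve, it is
rational or elliptic, so its degree exceeds $d^n$. Thus Lemma~\ref{l:gen}(b) applies to
every such $Y$ of positive dimension, and \eqref{e:poly} is available.

We may assume that $U$ is locally closed. Lemma~\ref{l:loc} gives discs in $X$ whose
Ahlfors currents are carried by $U$. Apply Lemma~\ref{l:cur} with $s=0$ and $\rho'=1$. By
\eqref{e:eta} and \eqref{e:gap}, we get $T(\omega_W)<(m-c_1d)T(\omega_x)$. Hence some
piece satisfies
\begin{equation}\label{e:piece}
T_Z(\omega_W)<(m-c_1d)\,T_Z(\omega_x).
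\end{equation}
In particular $T_Z(\omega_x)>0$. So $Y=x(Z)$ has positive dimension, it is charged by an
Ahlfors current, and its generic point lies in $U$.

By Lemma~\ref{l:bdpp} with $\phi$ constant, every dense open subset of $Z$ is met by a
curve satisfying \eqref{e:small} with $c=c_1$. The constructions of $\Psi$ and $\Lambda$
involve only ranks, determinants and factorizations. On a dense open subset of $Z$, they
therefore commute with passing from $\C(Z)$ to the function field of a curve. So they are
defined over $\C(Z)$, and we get a rational map $\phi=(x,\Lambda):Z\dashrightarrow\Fl_s$
with $s\le k_1$. The inequality \eqref{e:span} holds on \emph{all} curves meeting a dense
open subset of $Z$. It reads $h(\Lambda)\le\rho\,h(W)/(2d)$. By Lemma~\ref{l:bdpp} and
\eqref{e:piece},
\[
\int T_Z\wedge\phi^*\omega_\Lambda\le\frac\rho2\,T_Z(\omega_x).
\]

Extend $\phi$ to a rational map from the ambient manifold to a product of projective
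spaces. Choose a dense open set $U'\subset Z$, lying over $U$, along which $\phi$ is
regular. After removing finitely many subvarieties, the other pieces of $T$ contribute
as little as we wish on $U'$. So Lemma~\ref{l:loc} applies to $T$, $U'$ and $\phi$, with
$\alpha=\omega_x$ and $\beta=\omega_x+\omega_\Lambda/\rho$. It gives discs in $\Fl_s$
whose Ahlfors currents are carried over $U$.

Apply Lemma~\ref{l:cur} to these discs, with $\rho'=\rho$. Now $r\le(k_1+1)d$ and
$n\rho=O_\eps(1)$. By \eqref{e:cur} and \eqref{e:eta}, the new current $T'$ satisfies
\[
T'(\omega_W)\le\Big(O_\eps(1)+\frac d{4C(c_2)}\Big)T'(\omega_x)
<\frac d{2C(c_2)}\,T'(\omega_x).
\]
As before, we pass to a piece satisfying the strict inequality. Lemma~\ref{l:bdpp} then
gives a curve through a general point of its carrier on which \eqref{e:goal} holds.
\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
The set $\RR$ is algebraic, since rational curves of bounded degree degenerate to unions
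of rational curves. It is proper, since $X$ is of general type. By
Lemma~\ref{l:gen}(a), every curve of degree at most $k_2$ in $X$ lies in $\RR$. So
Proposition~\ref{p:key} shows that no Ahlfors current charges $X\setminus\RR$. In
particular, $\RR$ contains all rational and elliptic curves, hence all entire curves of
finite area. For the other entire curves, apply Lemma~\ref{l:whit} to $-\chi\omega$, where
$\chi\ge0$ is continuous, vanishes on $\RR$, and equals $1$ outside $\Omega$.
\end{proof}

\subsection{End of the proof}

Assume now that $d\ge(\frac32+\eps)n$. We use the preceding results with
$\min(1,\frac12+\eps)$ in place of $\eps$. Then the only integral curves of degree at most
$k_2$ in $X$ are lines, and all Ahlfors currents are carried by their union $\RR$. If
$\RR$ is empty, $X$ has no entire curve and we are done.

We shrink the Zariski open set of equations once more. By generic smoothness, the scheme
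$\mathcal F$ of lines in $X$ is smooth, and every line $\ell$ has $H^1(N_{\ell/X})=0$.
Pairs of meeting lines depend on $3n-2$ parameters and impose $2d+1$ conditions, so the
lines of $X$ are disjoint. A summand $\OO(1)$ in $N_{\ell/X}$ means that the $n-1$ normal
derivatives of $F$ along $\ell$ are linearly dependent. This imposes $d-n+2$ conditions,
besides the $d+1$ needed to contain $\ell$. The total exceeds $2n-2$, so it does not
occur. Hence $N_{\ell/X}$ is a sum of copies of $\OO$ and $\OO(-1)$. It follows that
$\RR$ is a submanifold, that $\pi:\RR\to\mathcal F$ is a $\PP^1$-bundle, and that the
normal bundle of $\RR$ is a sum of copies of $\OO(-1)$ on every fibre.

\begin{lem}\label{l:fano}
The manifold $\mathcal F$ has no nonzero Ahlfors current.
\end{lem}

\begin{proof}
Such a current would charge the open set of lines not contained in some hyperplane $H$.
On this set, $\ell\mapsto\ell\cap H$ is an embedding. By Lemma~\ref{l:loc}, its image $U$
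is charged by an Ahlfors current of $X$. Proposition~\ref{p:key} gives $x:C\to X$ with
generic point in $U$, and a line $\ell\subset X_{\bar K}$ through $x$ with $h(\ell)<h(x)$.
Since the lines are disjoint, $x=\ell\cap H$. This gives $h(x)\le h(\ell)$, a
contradiction.
\end{proof}

\begin{proof}[Proof of {\rm(i)}]
Let $\tilde X$ be the blow-up of $X$ along $\RR$, with exceptional divisor $E$ and a
K\"ahler form $\tilde\omega$. The fibres of $E\to\mathcal F$ are products of $\PP^1$ and a
projective space, and $\OO(-E)$ restricts to $\OO(1,1)$ on them. So
$\OO(-E)\otimes\pi^*\OO(a)$ is ample on $E$ for $a$ large.

An Ahlfors current $T$ on $\tilde X$ projects to an Ahlfors current on $X$, so it is
carried by $E$. By Lemmas~\ref{l:loc} and~\ref{l:fano}, $T\cdot\pi^*\OO(1)=0$. Hence there
is $c>0$, independent of $T$, such that
\begin{equation}\label{e:neg}
-T\cdot E\ge2c\,T(\tilde\omega).
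\end{equation}

Suppose that $f$ is an entire curve in $\tilde X$ not contained in $E$. After composing
with the exponential if necessary, it has infinite area. Let $s_E$ be the canonical
section of $\OO(E)$, for a metric with $\|s_E\|\le1$. Put $\Phi=\log\|s_E\circ f\|\le0$,
and let $\mu(r)$ be its mean on $|z|=r$. The Poincar\'e--Lelong formula, \eqref{e:neg} and
Lemma~\ref{l:whit} give, for large $r$,
\[
r\frac d{dr}\int_0^12(1-\tau)\,\mu(\tau r)\,d\tau
=\int_{\D_r}\Big(1-\frac{|z|}r\Big)^2dd^c\Phi
\ge c\,\langle f,\tilde\omega\rangle_r\ge1 .
\]
This is incompatible with $\mu\le0$. So every entire curve of $X$ lies in $\RR$. Its image
in $\mathcal F$ is constant by Lemma~\ref{l:fano}, and therefore it lies in a line.
\end{proof}

\section{Some discussion}\label{s:disc}

The two constants in the Main Theorem are optimal. For $d\le n$, the hypersurface is
covered by rational curves, so no proper subset has the properties in (ii). For (i),
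assume that $2d+1\le3n-1$, and let $\Gamma=\{Q=x_3=\dots=x_n=0\}$ be a smooth conic. For
$F=QG_0+\sum_{i\geq 3}x_iG_i$, the forms $G_i|_\Gamma$ define a map
\[
H^0\big(\PP^1,\OO(4)\oplus\OO(2)^{n-2}\big)\longrightarrow H^0\big(\PP^1,\OO(2d)\big),
\]
whose source has dimension $3n-1$. It is onto for suitable monomials $G_i|_\Gamma$. So
$\Gamma$ follows all small deformations of $F$, and a generic hypersurface of degree
$d\le(3n-2)/2$ contains a smooth conic.

Our result falls short of the full conjectures in three ways. First, the discarded
directions in Lemma~\ref{l:lift} force $n$ to be large. We do not recover the dimensions
$3\le n\le6$ of \cite{Hu}, and the existence of hyperbolic hypersurfaces of degree
$2n-2$ for $4\le n\le12$ is not addressed. Second, the set of equations has full measure,
but we do not know that it contains a Zariski open set. Third, for $d$ between
$(1+\eps)n$ and $\frac32n$, we prove concentration of the area and not algebraic
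degeneracy. In that range lines meet one another, and we have no substitute for
\eqref{e:neg}. The last argument above would give the Green--Griffiths--Lang conjecture
for these hypersurfaces if the following statement held.

\begin{conj}
For $X$ as in {\rm(ii)}, there are a smooth projective modification $\tilde X\to X$ and an
effective divisor $E$ lying over $\RR$ such that $T\cdot E<0$ for every nonzero current
$T$ in the closed convex cone generated by the Ahlfors currents of $\tilde X$.
\end{conj}

\end{document}
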